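\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Bernstein theorem for variational problems of linear growth in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every entire solution of a planar elliptic equation $\dv G(\nabla u)=0$ with $G$ bounded is affine, unless the range of $G$ is a triangle or a quadrilateral. Each triangle and each convex quadrilateral is the range for some counterexample. The ellipticity may degenerate at any rate, and unbounded ranges are classified as well. It follows that a regular variational problem $\int g(|\nabla u|)$ has the Bernstein property if and only if $g$ grows linearly. We also obtain an estimate of Heinz type.
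\end{abstract}

\maketitle

\section{Introduction}

In this paper $G:\RR^2\to\RR^2$ is a $C^1$ vector field with $\xi\cdot DG(p)\,\xi>0$ for all $p$ and all $\xi\ne0$, and $u$ is a $C^2$ solution of
\begin{align}\label{e:main}
\dv G(\nabla u)=0\,.
\end{align}
The main case is a regular variational problem $\int f(\nabla u)$, where $G=\nabla f$ and $D^2f>0$. The range $N=G(\RR^2)$ is open and convex, \cite{Mi}. When $G=\nabla f$, it is bounded exactly when $f$ has linear growth, that is, $|f(p)|\le C\,(1+|p|)$.

Call a nonempty open convex set $N\subset\RR^2$ \emph{exceptional} if the cone $\{t\,(\sigma,1)\,|\,t>0,\ \sigma\in N\}$ is an intersection of at most four open linear half-spaces of $\RR^3$. The bounded exceptional sets are the triangles and the convex quadrilaterals.

\vskip2mm
The main result is a Bernstein theorem whose only hypothesis is on the shape of $N$:

\begin{Thm}\label{t:bernstein}
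If $G(\RR^2)$ is not exceptional, then every solution of \eqref{e:main} on $\RR^2$ is affine. In particular, this holds if $G$ is bounded and its range is not a triangle or a quadrilateral.
\end{Thm}

Some sets have to be left out. The function $x_1x_2$ solves \eqref{e:main} for $f=\sqrt{1+p_1^2}+\sqrt{1+p_2^2}$, cf. \cite{BFF}, and here $N$ is a square. In fact, none of the exceptions can be removed:

\begin{Thm}\label{t:sharp}
For each exceptional $N$ there is a smooth $f$ with $D^2f>0$ and $\nabla f(\RR^2)=N$ whose Euler--Lagrange equation has a smooth entire solution that is not affine.
\end{Thm}

For an isotropic integrand, $N$ is a disk or the plane, and we get a complete classification:

\begin{Cor}\label{c:isotropic}
Let $f(p)=g(|p|)$ be smooth on $\RR^2$ with $D^2f>0$. All entire solutions of $\dv\nabla f(\nabla u)=0$ are affine if and only if $f$ has linear growth.
\end{Cor}

Bernstein, \cite{B}, proved that entire solutions are affine for the area integrand, and it is a classical problem to find the other equations with this property. Positive results are due to Bers, Finn, Jenkins and Simon, \cite{Be,F,J,Si}. They impose quantitative conditions on the coefficients for large gradients, the model being the minimal surface equation. In the opposite direction, J.C.C. Nitsche and J.A. Nitsche, \cite{NN}, showed in 1959 that $\int g(|\nabla u|)$ has entire solutions that are not affine whenever
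\begin{align}\label{e:nitsche}
\int_1^\infty\frac{a(t)}{1+a(t)}\,\frac{dt}{t}=\infty\,,\qquad\text{where }a(t)=\frac{t\,g''(t)}{g'(t)}\,.
\end{align}
Linear growth means that $\int_1^\infty a(t)\,dt/t<\infty$, so their criterion never applies in that case. This leaves the question of whether linear growth alone gives a Bernstein theorem. Bildhauer and Fuchs have studied it in a series of papers, one of them with Farquhar. They reach the conclusion under additional assumptions on the solution, such as $|u|\le C\,(1+|x|)$, \cite{BF1}, or a balance between the two partial derivatives, \cite{BFF,BF2}; see also \cite{BF3}.

Corollary \ref{c:isotropic} answers this question for isotropic integrands. It also shows that \eqref{e:nitsche} is necessary when $a$ is bounded, but not in general, since $a$ can have tall thin spikes. Theorems \ref{t:bernstein} and \ref{t:sharp} determine exactly which ranges force the Bernstein property. For an anisotropic $f$ with exceptional range, we do not decide whether the property must fail.

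\vskip2mm
We will work with the conjugate function $v$, whose gradient is $G(\nabla u)$ rotated by a right angle. It satisfies
\begin{align}\label{e:Q}
\nabla v\in O\qquad\text{and}\qquad|D^2v|^2\le-\Lambda(\nabla v)\,\det D^2v\,,
\end{align}
where $O\subset\RR^2$ is open and convex and $\Lambda:O\to[1,\infty)$ is bounded on compact subsets of $O$. Nothing is known about $\Lambda$ near $\partial O$. Theorem \ref{t:bernstein} is a special case of a Liouville theorem for this inequality:

\begin{Thm}\label{t:liouville}
If $O$ is not exceptional and $v\in C^2(\RR^2)$ satisfies \eqref{e:Q}, then $v$ is affine.
\end{Thm}

This covers every equation $a_{ij}(\nabla v)\,v_{ij}=0$ with $a_{ij}$ continuous and positive definite on $O$. When $O$ is a disk, it includes Calabi's theorem for entire maximal surfaces, \cite{C}, and it applies to subsonic potential flows whose Mach number is not bounded away from one.

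The Liouville theorem comes from a local estimate:

\begin{Thm}\label{t:holder}
Let $O$ be bounded and not exceptional, and let $\delta>0$. There are $C$ and $\alpha>0$, depending only on $O$, $\Lambda$ and $\delta$, so that if $v\in C^2(B_R)$ satisfies \eqref{e:Q} and $\dist(\nabla v(0),\partial O)\ge\delta$, then
\begin{align}
|\nabla v(x)-\nabla v(0)|\le C\,\left(\frac{|x|}{R}\right)^\alpha\qquad\text{on }B_R\,.\notag
\end{align}
\end{Thm}

In terms of $u$, this gives an analog of Heinz's curvature estimate for minimal graphs, \cite{H}:

\begin{Cor}\label{c:heinz}
Let $G$ be smooth and bounded, with range that is not a triangle or a quadrilateral. If $u$ solves \eqref{e:main} on $B_R$ and $|\nabla u(0)|\le M$, then $|D^2u(0)|\le C(G,M)/R$.
\end{Cor}

The starting point is the proof by Colding and Minicozzi, \cite{CM}, of a Liouville theorem on minimal disks. They bound an energy with a cutoff function, use the maximum principle to see that level sets are long, and then bound the oscillation by the coarea formula. Lemma \ref{l:osc} carries this out for $\nabla v$ in the region where it is away from $\partial O$. It remains to rule out that $\nabla v$ stays close to $\partial O$ on a long annulus. If it did, then the four regions that meet at a saddle point would give four directions in which $v$ changes at nearly the largest rate that $O$ allows. We show that such directions exist only if $O$ has at most four sides.

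Two further ingredients have close precedents in the work of De Silva and Savin on limit shapes, \cite{DS}. These are the integration by parts that bounds the energy, and the control of the gradient modulo the boundary of its range. Following a function along the regions cut out by a plane is a device that goes back to Bernstein; it is used in \cite{DS} and in Savin's work on infinity harmonic functions, \cite{Sa}.

\section{Oscillation of the gradient}

Until Subsection \ref{s:global}, $O$ is bounded with diameter $L$, the function $v\in C^2(B_R)$ satisfies \eqref{e:Q}, and $P=\nabla v$. Set
\begin{align}
O_\delta=\{p\in O\,|\,\dist(p,\partial O)\ge\delta\}\qquad\text{and}\qquad\Lambda_\delta=\sup_{O_\delta}\Lambda\,.
\end{align}
If $v$ is not affine, then it has the following standard properties:
\begin{enumerate}
\item[(A)] $P$ is an open map, and $\det D^2v<0$ on a dense set.
\item[(B)] For any affine $\ell$, the function $v-\ell$ has no local maximum or minimum.
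\end{enumerate}
Indeed, $\Lambda(P)$ is bounded on each smaller disk, so $(v_1,-v_2)$ is quasiregular there. A quasiregular map is constant or open; see section 5.5 in \cite{AIM}. If $\det D^2v$ vanished on an open set, then so would $D^2v$, contradicting openness. This gives (A). By \eqref{e:Q}, the eigenvalues of $D^2v$ are both zero or have opposite signs and locally bounded ratios. Thus $v-\ell$ solves a locally uniformly elliptic equation $a_{ij}(x)\,w_{ij}=0$. By Hopf's strong maximum principle (theorem 3.5 in \cite{GT}), it would be constant near a local extremum, and (A) excludes this.

We first bound the energy. For $\eta\in C_c^\infty(B_R)$, integrating by parts twice gives
\begin{align}
-\int\eta\,\det D^2v=\frac12\int\left(\eta_{22}\,v_1^2-2\,\eta_{12}\,v_1v_2+\eta_{11}\,v_2^2\right)
\end{align}
for smooth $v$, and hence for $v\in C^2$ by approximation. After subtracting a linear function from $v$, we have $|\nabla v|\le L$. Choose $\eta\ge0$ equal to one on $B_{R/2}$ with $|D^2\eta|\le C\,R^{-2}$. Since $\det D^2v\le0$, there is a universal constant $C_0$ so that
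\begin{align}\label{e:energy}
\int_{B_{R/2}}|\det D^2v|\le C_0\,L^2\,.
\end{align}

The next lemma turns small energy into small oscillation. Its proof follows that of the oscillation lemma in \cite{CM}.

\begin{Lem}\label{l:osc}
Suppose that $B_{2r}(x_0)\subset B_R$, $P(x_0)\in O_{2\delta}$, and
\begin{align}\label{e:small}
\int_{B_{2r}(x_0)}|\det D^2v|<\frac{\delta^2}{16\,\pi\,\Lambda_\delta}\,.
\end{align}
Then $|P-P(x_0)|<\delta$ on $\overline{B_r(x_0)}$.
\end{Lem}

\begin{proof}
All disks in the domain are centered at $x_0$. Set $\rho=|P-P(x_0)|$, and suppose that $\rho\ge\delta$ somewhere in $\overline{B_r}$. Then $P$ is open by (A), so $\rho$ has no local maximum. Therefore $\max_{\partial B_t}\rho\ge\delta$ for each $t\in(r,2r)$.

We claim that also $\min_{\partial B_t}\rho<\delta/2$. Otherwise $P(\partial B_t)$ misses the open disk $D$ of radius $\delta/2$ about $P(x_0)$. The set $D\cap P(B_t)$ is then nonempty, open and closed in $D$, so it is all of $D$. The area formula gives $\int_{B_t}|\det D^2v|\ge\pi\,\delta^2/4$, contrary to \eqref{e:small}.

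It follows that for each $s\in(\delta/2,\delta)$ the level set $\{\rho=s\}$ meets every circle $\partial B_t$ with $r<t<2r$. Hence its length in $B_{2r}$ is at least $r$. On $E=B_{2r}\cap\{\delta/2<\rho<\delta\}$ we have $P\in O_\delta$, and so
\begin{align}
|\nabla\rho|^2\le|D^2v|^2\le\Lambda_\delta\,|\det D^2v|\,.
\end{align}
The coarea formula, the Cauchy--Schwarz inequality and \eqref{e:small} now give
\begin{align}
\frac{r\,\delta}{2}\le\int_E|\nabla\rho|\le\left(4\,\pi\,r^2\,\Lambda_\delta\int_{B_{2r}}|\det D^2v|\right)^{\frac12}<\frac{r\,\delta}{2}\,,
\end{align}
which is impossible.
\end{proof}

\subsection{Four directions from a saddle}

The shape of $O$ enters only through the following lemma.

\begin{Lem}\label{l:four}
Suppose that $O$ is not a triangle or a quadrilateral. Given $\delta>0$, there is $T\ge\max\{2,4/\delta\}$, depending only on $O$ and $\delta$, so that if $P(0)\in O_\delta$ and $0<T\,r<R$, then $P(x)\in O_{2/T}$ for some $x$ with $r\le|x|\le T\,r$.
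\end{Lem}

\begin{proof}
Suppose not. After scaling to $r=1$, we get for each large integer $k$ a solution $v_k$ of \eqref{e:Q} on a disk containing $\overline{B_k}$ with
\begin{align}
\nabla v_k(0)\in O_\delta\qquad\text{and}\qquad\nabla v_k(x)\notin O_{2/k}\ \text{ for }1\le|x|\le k\,.
\end{align}
The function $\Lambda$ may depend on $k$. Since $v_k$ is not affine, (A) gives $z_k\in B_1$ with $\det D^2v_k(z_k)<0$ and $q_k=\nabla v_k(z_k)\in O_{\delta/2}$.

Fix $k$ for the moment. Set $S=k-1$ and $\theta=1-4/(k\,\delta)>0$, and define
\begin{align}
w(x)=v_k(z_k+x)-v_k(z_k)-q_k\cdot x\quad\text{on }\overline{B_S}\,,\qquad h_k(x)=\max_{p\in\overline O}\,(p-q_k)\cdot x\,.
\end{align}
The support function $h_k$ is sublinear and satisfies $\frac\delta2\,|x|\le h_k(x)\le L\,|x|$. By convexity, $q_k+\theta\,(\overline O-q_k)\subset O_{(1-\theta)\delta/2}=O_{2/k}$. Therefore
\begin{align}\label{e:outside}
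\nabla w(x)\notin\theta\,(\overline O-q_k)\qquad\text{for }2\le|x|\le S\,.
\end{align}

\vskip1mm
\noindent\emph{Step 1: Four points on the circle.}
The origin is a nondegenerate saddle of $w$. Thus there are two perpendicular segments centered at the origin so that, away from the origin, $w>0$ on the first and $w<0$ on the second. Take either half of the first segment, with the origin removed, and let $D$ be the component of $\overline{B_S}\cap\{w>0\}$ that contains it. Let $b$ be a maximum point on $\overline D$ of
\begin{align}
\varphi=w-\theta\,\max\{h_k-2L,\,0\}\,.
\end{align}
Since $\varphi=w$ near the origin, $\varphi(b)>0$. Hence $w(b)>0$, and $D$ contains a neighborhood of $b$ in $\overline{B_S}$.

We claim that $|b|=S$. If not, then $b$ is an interior local maximum of $\varphi$. By (B) we must have $h_k(b)\ge2L$, so $|b|\ge2$. For any $y\in\RR^2$ and small $s>0$, sublinearity gives
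\begin{align}
w(b+s\,y)-w(b)\le\theta\,s\,h_k(y)\,.
\end{align}
Thus $\nabla w(b)\cdot y\le\theta\,h_k(y)$ for all $y$. This says that $\nabla w(b)\in\theta\,(\overline O-q_k)$, contradicting \eqref{e:outside}.

The two halves of the first segment give points $b_1,b_2\in\partial B_S$ in this way. The same argument for $-w$, with $h_k(-x)$ in place of $h_k(x)$, gives points $a_1,a_2\in\partial B_S$ from the two halves of the second segment. They satisfy
\begin{align}
w(b_j)>\theta\,h_k(b_j)-2L\qquad\text{and}\qquad-w(a_i)>\theta\,h_k(-a_i)-2L\,.
\end{align}
Since $\nabla w\in O-q_k$ along the chord from $a_i$ to $b_j$, we get for all $i,j\in\{1,2\}$ that
\begin{align}\label{e:almost}
h_k(b_j-a_i)\ge w(b_j)-w(a_i)>\theta\,\big(h_k(b_j)+h_k(-a_i)\big)-4L\,.
\end{align}

\vskip1mm
\noindent\emph{Step 2: The points alternate.}
We show that
\begin{enumerate}
\item[($\star$)] every arc of the circle that contains $b_1$ and $b_2$ also contains $a_1$ or $a_2$.
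\end{enumerate}
The components in Step 1 are path connected. So the first segment extends to a path in $\overline{B_S}$ from $b_1$ to $b_2$ on which $w>0$ except for one passage through the origin. Likewise, the second extends to a path from $a_1$ to $a_2$ on which $w<0$ except for one passage through the origin. If ($\star$) failed, we could close the first path by an arc of $\partial B_S$ that misses $a_1$ and $a_2$, and close the second outside $\overline{B_S}$. These two closed curves would meet exactly once and cross transversally there. This is impossible, as closed curves in the plane have even intersection number.

\vskip1mm
\noindent\emph{Step 3: The limit.}
Divide the four points by $S$ and let $k\to\infty$ along a subsequence. We get unit vectors, again denoted by $a_i$ and $b_j$, and $q_k\to q\in O$. The $h_k$ converge locally uniformly to the support function $h$ of $\overline O-q$. Property ($\star$) passes to the limit, since a closed arc that misses $a_1$ and $a_2$ can be enlarged slightly and still miss them. From \eqref{e:almost},
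\begin{align}\label{e:equal}
h(b_j-a_i)\ge h(b_j)+h(-a_i)>0\,.
\end{align}
In particular $b_j\ne a_i$, so $b_j$ and $-a_i$ are the ends of a closed arc $I_{ij}$ of length less than $\pi$, possibly a point. Choose $p_{ij}\in\overline O-q$ with $p_{ij}\cdot(b_j-a_i)=h(b_j-a_i)$. Then \eqref{e:equal} forces $p_{ij}\cdot b_j=h(b_j)$ and $p_{ij}\cdot(-a_i)=h(-a_i)$. By sublinearity,
\begin{align}\label{e:linear}
h(x)=p_{ij}\cdot x\qquad\text{for }x\in I_{ij}\,.
\end{align}

The four arcs $I_{ij}$ cover the unit circle. To see this, suppose that they all miss some point, and choose a continuous angle function on the complement of that point. Let $\beta_j$ be the angle of $b_j$ and $\gamma_i$ the angle of $-a_i$. Then $|\beta_j-\gamma_i|$ is the length of $I_{ij}$, so it is less than $\pi$. Consequently $|\beta-\gamma_i|<\pi$ for every $\beta$ between $\beta_1$ and $\beta_2$. The arc formed by these angles $\beta$ contains $b_1$ and $b_2$ but neither $a_1$ nor $a_2$, contradicting ($\star$).

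It now follows from \eqref{e:linear} that $h(x)=\max_{i,j}\,p_{ij}\cdot x$ for all $x$. Hence $\overline O-q$ is the convex hull of the $p_{ij}$, and $O$ is a triangle or a quadrilateral. This contradiction proves the lemma.
\end{proof}

\subsection{H\"older estimate}

We apply the two lemmas on an annulus with little energy.

\begin{proof}[Proof of Theorem \ref{t:holder}]
We may assume that $v$ is not affine. Let $T$ be given by Lemma \ref{l:four}, set $\epsilon=1/(13\,T)$, and fix an integer $n$ with
\begin{align}
\frac{C_0\,L^2}{n}<\frac{\epsilon^2}{16\,\pi\,\Lambda_\epsilon}\,.
\end{align}
Let $r_j=(4T)^{-j}R$ for $j=1,\dots,n$. The annuli $\{r_j/2<|x|<2\,T\,r_j\}$ are disjoint and lie in $B_{R/2}$. By \eqref{e:energy}, there is an $r=r_j$ so that
\begin{align}\label{e:annulus}
\int_{\{r/2<|x|<2Tr\}}|\det D^2v|<\frac{\epsilon^2}{16\,\pi\,\Lambda_\epsilon}\,.
\end{align}
Lemma \ref{l:four} gives a point $x_0$ with $s=|x_0|\in[r,T\,r]$ and $P(x_0)\in O_{26\,\epsilon}$.

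Any point of $\partial B_s$ can be reached from $x_0$ by at most $13$ steps along $\partial B_s$ of length at most $s/4$. Each disk of radius $s/2$ centered on $\partial B_s$ lies in the annulus in \eqref{e:annulus}. By induction and Lemma \ref{l:osc}, $P$ changes by less than $\epsilon$ in each step and remains in $O_{13\,\epsilon}\subset O_{2\epsilon}$. Thus $|P-P(x_0)|\le1/T$ on $\partial B_s$. Since $P$ is open, the same bound holds on $B_s$. With $c=(4T)^{-n}$, we conclude that
\begin{align}\label{e:trapped}
|P-P(0)|\le\frac2T\le\frac\delta2\,,\qquad\text{and so}\quad P\in O_{\delta/2}\quad\text{on }B_{cR}\,.
\end{align}

On $B_{cR}$, the inequality in \eqref{e:Q} therefore holds with the constant $\Lambda_{\delta/2}$. Morrey's interior H\"older estimate for bounded quasiregular maps (theorem 12.3 in \cite{GT}) gives
\begin{align}
|P(x)-P(0)|\le C\,L\,\left(\frac{|x|}{c\,R}\right)^\alpha\qquad\text{on }B_{cR/2}\,,
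\end{align}
where $C$ and $\alpha>0$ depend only on $\Lambda_{\delta/2}$. On the rest of $B_R$, the claim follows from $|P-P(0)|\le L$.
\end{proof}

\subsection{Liouville and Bernstein theorems}\label{s:global}

From now on $O$ may be unbounded. We reduce to the bounded case by writing the graph of $v$ as a graph in another direction.

\begin{proof}[Proof of Theorem \ref{t:liouville}]
If $O$ is bounded, let $R\to\infty$ in Theorem \ref{t:holder}.

In general $O$ contains no line, since planes, half-planes and strips are exceptional. Hence the closure of the cone
\begin{align}\label{e:cone}
K=\{t\,(-p,1)\,|\,t>0,\ p\in O\}
\end{align}
contains no line, and there is $e\in\RR^3$ with $n\cdot e\ge|n|$ for all $n\in K$. The function $\Psi=x_3-v(x_1,x_2)$ has $\nabla\Psi\in K$, so $\partial_e\Psi\ge1$. Choose linear coordinates $y$ on $\RR^3$ with $\partial/\partial y_3=e$. Then $\{\Psi=0\}$ is an entire $C^2$ graph $y_3=\tilde v(y_1,y_2)$.

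In the dual coordinates, $K$ has the form \eqref{e:cone} for a bounded open convex set $\tilde O$. This set is not exceptional, because that is a linearly invariant property of $K$. Moreover $\nabla\tilde v=\Pi(\nabla v)$ at corresponding points, where $\Pi:O\to\tilde O$ is a projective diffeomorphism. Differentiating $\Psi=0$ twice along the graph gives
\begin{align}
D^2\tilde v=(\partial_e\Psi)^{-1}\,Q^T\,D^2v\;Q\,,
\end{align}
where $Q$ is the differential of $(y_1,y_2)\mapsto(x_1,x_2)$ along the graph. The matrix $Q$ is determined by the tangent plane, and it is a continuous function of $\nabla v\in O$ with invertible values. Thus $\tilde v$ satisfies \eqref{e:Q} for $\tilde O$, with the locally bounded function $(\Lambda\,|Q|^4/(\det Q)^2)\circ\Pi^{-1}$ in place of $\Lambda$. By the bounded case, the graph is a plane.
\end{proof}

Let $J$ denote rotation of the plane by $\pi/2$.

\begin{proof}[Proof of Theorem \ref{t:bernstein}]
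By \eqref{e:main}, there is $v\in C^2$ with $\nabla v=J\,G(\nabla u)$. This gradient lies in $O=JN$, which is not exceptional. Let $\kappa(p)\ge1$ be the ratio of the eigenvalues of the symmetric part of $DG(p)$. Writing $\tr(DG\,D^2u)=0$ in a basis that diagonalizes $D^2u$ shows that $|D^2u|^2\le-2\,\kappa\,\det D^2u$. Since $D^2v=J\,DG\,D^2u$ and $\det DG>0$, we get
\begin{align}
|D^2v|^2\le-\frac{2\,\kappa\,|DG|^2}{\det DG}\,\det D^2v\,,
\end{align}
with the coefficient evaluated at $\nabla u$. The map $G$ is a strictly monotone local diffeomorphism, so $JG$ is a diffeomorphism onto $O$. The coefficient is therefore a continuous function of $\nabla v\in O$, and \eqref{e:Q} holds. By Theorem \ref{t:liouville}, $\nabla v$ is constant, and hence so is $\nabla u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:heinz}]
Scale so that $R=1$ and define $v$ as above. Then $\nabla v(0)\in O_\delta$ for some $\delta=\delta(G,M)>0$. By \eqref{e:trapped}, $|\nabla u|\le C(G,M)$ on a disk $B_c$ with $c=c(G,M)>0$. There \eqref{e:main} is uniformly elliptic. The interior $C^{1,\alpha}$ estimate and the Schauder estimate (theorems 12.4 and 6.2 in \cite{GT}) bound $|D^2u(0)|$.
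\end{proof}

\section{Entire solutions that are not affine}

\subsection{Exceptional ranges}

In the two main cases we construct the graph of the conjugate function first.

\begin{proof}[Proof of Theorem \ref{t:sharp}]
If $N$ is a product of two open intervals, take $f=f_1(p_1)+f_2(p_2)$, where $f_i''>0$ and the $f_i'$ have these intervals as ranges, and take $u=x_1x_2$. For an invertible matrix $A$, replacing $f$ by $f(A^Tp)+b\cdot p$ and $u$ by $u(A^{-1}x)$ changes $N$ to $AN+b$. This covers the plane, half-planes and strips. It also covers sectors and half-strips, which are the unbounded sets whose cone contains no line and has three faces. What is left are triangles, and sets whose cone contains no line and has four faces.

Both are handled by the following construction. Let $K\subset\RR^3$ be a cone that is linearly equivalent to the cone over $N$. Let $\Phi$ be smooth, convex and homogeneous of degree one on $K$, with Hessian of rank two. Let $\Psi$ be smooth on $\RR^3$ with $\nabla\Psi\in K$ and
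\begin{align}\label{e:param}
\tr\big(D^2\Phi(\nabla\Psi)\,D^2\Psi\big)=0\qquad\text{on }\Sigma=\{\Psi=0\}\,.
\end{align}
Regarding $K$ as a set of covectors, \eqref{e:param} does not depend on the choice of linear coordinates. It is also unchanged when $\Psi$ is multiplied by a smooth positive function, since $D^2\Phi(n)\,n=0$.

Choose coordinates $x$ in which $K$ has the form \eqref{e:cone} with $O=JN$, and set $e=\partial/\partial x_3$. Then $n\cdot e>0$ on $K$, and also on $\overline K\setminus\{0\}$ if $N$ is bounded. The function $H(p)=\Phi(-p,1)$ has $D^2H>0$ on $O$. Suppose that
\begin{enumerate}
\item[(a)] $\Sigma$ meets every line parallel to $e$ and is not a plane;
\item[(b)] $\nabla H$ maps $O$ onto $\RR^2$.
\end{enumerate}
Since $\partial_e\Psi>0$, (a) shows that $\Sigma$ is a smooth entire graph $x_3=v(x_1,x_2)$ with $\nabla v\in O$ not constant. Equation \eqref{e:param} becomes $\dv\nabla H(\nabla v)=0$, so there is a smooth $u$ with $\nabla u=J^T\nabla H(\nabla v)$. Let $f$ be the Legendre transform of $\sigma\mapsto H(J\sigma)$. By (b), $f$ is smooth on $\RR^2$ with $D^2f>0$ and $\nabla f(\RR^2)=N$. Finally, $\nabla f(\nabla u)=J^T\nabla v$ is divergence free and not constant. It remains to find $\Phi$ and $\Psi$.

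\vskip1mm
\noindent\emph{Triangles.}
Let $K$ be the positive octant, and let $\psi:\RR\to\RR$ be the inverse of $s\mapsto\int_0^s\exp(\tau^2)\,d\tau$. This is an odd increasing diffeomorphism with $\psi''=-2\,\psi\,(\psi')^2$. Set
\begin{align}
\Phi(n)=-(n_1n_2n_3)^{\frac13}\qquad\text{and}\qquad\Psi(y)=\psi(y_1)+\psi(y_2)+\psi(y_3)\,.
\end{align}
Since $\Phi_{ii}=-\frac29\,\Phi/n_i^2$, the left side of \eqref{e:param} equals $\frac49\,\Phi(\nabla\Psi)\,\Psi$, which vanishes on $\Sigma$.

All entries of $e$ are positive, so $\Psi$ takes every value on each line parallel to $e$. The surface $\Sigma$ contains $0$, $(1,-1,0)$ and $(1,0,-1)$. It does not contain $(2,-1,-1)$, because $\psi(2)<2\,\psi(1)$. This gives (a).

For (b), fix $m$ in the bounded slice $K\cap\{n\cdot e=1\}$ and let $n$ tend to the boundary of the slice. Then
\begin{align}
\nabla\Phi(n)\cdot(n-m)=\Phi(n)+\frac{(n_1n_2n_3)^{\frac13}}{3}\sum_i\frac{m_i}{n_i}\ge\Phi(n)+\frac{\min m_i}{3}\left(\frac{\max n_i}{\min n_i}\right)^{\frac13}\to\infty\,.
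\end{align}
Thus $\nabla H:O\to\RR^2$ is a proper local diffeomorphism, and so it is onto.

\vskip1mm
\noindent\emph{Four faces.}
The edges of such a cone, in cyclic order, have generators with $g_1+g_3=g_2+g_4$. Hence any two of these cones are linearly equivalent, and we can take $K=\{|n_1|<n_3,\ |n_2|<n_3\}$. Let $k(s)=(1-s^2)^{-1}$ on $(-1,1)$, let $\phi$ be its Legendre transform, and set
\begin{align}
\Phi(n)=n_3\,k\left(\frac{n_1}{n_3}\right)+n_3\,k\left(\frac{n_2}{n_3}\right)\qquad\text{and}\qquad\Psi(y)=y_3+\phi(y_1)-\phi(y_2)\,.
\end{align}
Equation \eqref{e:param} follows from $k''(\pm\phi')\,\phi''=1$. We have $|\phi'|<1$ and $\phi\ge-1$, and
\begin{align}
|t|-\phi(t)=\min_s\,\big(|t|\,(1-s)+k(s)\big)\to\infty\qquad\text{as }|t|\to\infty\,.
\end{align}
So both functions $t\pm\phi(t)$ are increasing diffeomorphisms of $\RR$. Since $n\cdot e>0$ on $K$, the entries of $e$ satisfy $e_3\ge|e_1|+|e_2|$. Write $\Psi(y+t\,e)$ as
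\begin{align}
\big[y_3+(e_3-|e_1|-|e_2|)\,t\big]+\big[|e_1|\,t+\phi(y_1+e_1t)\big]+\big[|e_2|\,t-\phi(y_2+e_2t)\big]\,.
\end{align}
Each bracket is constant or an increasing diffeomorphism of $\RR$, and they are not all constant. As $\Sigma$ is clearly not a plane, (a) holds.

Finally, $\Phi(n)/|n|\to\infty$ as $n/|n|\to\partial K$. Therefore $H(p)/(1+|p|)\to\infty$ as $p$ leaves every compact subset of $O$. It follows that $H(p)-\xi\cdot p$ has a minimum in $O$ for each $\xi\in\RR^2$, which is (b).
\end{proof}

\subsection{Isotropic integrands}

For superlinear growth we use the classical method of separating variables after a Legendre transformation; cf. \cite{NN}.

\begin{proof}[Proof of Corollary \ref{c:isotropic}]
If $f$ has linear growth, then $N$ is a disk and Theorem \ref{t:bernstein} applies. Suppose instead that $g'(t)\to\infty$. Consider the linear elliptic equation
\begin{align}\label{e:hodograph}
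f_{22}\,w_{11}-2\,f_{12}\,w_{12}+f_{11}\,w_{22}=0
\end{align}
in the $p$-plane, with polar coordinates $(t,\vartheta)$. It is invariant under rotations and reflections. By uniqueness, its smooth solution on the unit disk with boundary values $\cos2\vartheta$ has the form $w=\rho(t)\cos2\vartheta$, where
\begin{align}\label{e:ode}
t^2\rho''+a\,(t\,\rho'-4\,\rho)=0
\end{align}
and $a=t\,g''/g'>0$. This linear equation extends $w$ to a smooth solution on the whole plane. Since $a=1+O(t^2)$, equation \eqref{e:ode} has a basis of solutions asymptotic to $t^2$ and $t^{-2}$ as $t\to0$. As $\rho$ is bounded near zero and nontrivial, we can multiply by a constant to get $w=p_1^2-p_2^2+O(|p|^3)$.

Set $A=\rho'$ and $B=\rho/t$, so that
\begin{align}\label{e:AB}
t\,A'=a\,(4B-A)\qquad\text{and}\qquad t\,B'=A-B\,.
\end{align}
For small $t$ we have $0<B<A<4B$. While this holds, $A$ and $B$ increase. It cannot fail at a first time, because $(A-B)'>0$ when $A=B>0$ and $(4B-A)'>0$ when $A=4B>0$. So it holds for all $t>0$.

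If $A$ and $B$ were bounded, they would have positive limits $A_\infty$ and $B_\infty$. Since $\int_1^\infty dt/t=\infty$, the second equation in \eqref{e:AB} would give $A_\infty=B_\infty$. Since $a/t=(\log g')'$ also has infinite integral, the first would give $A_\infty=4B_\infty$. Hence $A$ and $B$ both tend to infinity. We compute
\begin{align}
|\nabla w|^2&=A^2\cos^22\vartheta+4B^2\sin^22\vartheta\,,\\
t^2\det D^2w&=-a\,(4B-A)^2\cos^22\vartheta-4\,(A-B)^2\sin^22\vartheta<0\,,
\end{align}
and $\det D^2w(0)=-4$. Thus $\nabla w$ is a proper local diffeomorphism of $\RR^2$, and so a diffeomorphism.

Define $u(x)=x\cdot p-w(p)$, where $x=\nabla w(p)$. Then $u$ is smooth on $\RR^2$ with $\nabla u=p$ and $D^2u=(D^2w)^{-1}$. By \eqref{e:hodograph}, $u$ solves the Euler--Lagrange equation, and it is not affine.
\end{proof}

\end{document}
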